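\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}

\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}_n}
\newcommand{\Hau}{\mathcal{H}^{Q-1}}
\newcommand{\bd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{observ}{Observation}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Rectifiability of quasispheres in the Heisenberg group $\Hn$ and the boundary absolute continuity of quasiconformal mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
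We prove that a quasiconformal mapping of the Heisenberg group $\Hn$ whose dilatation is below a threshold $K_0(n)>1$ takes every compact smooth hypersurface to an Ahlfors regular, rectifiable set of codimension one. For bounded mappings of small dilatation defined only on a ball, or on any smooth domain, we obtain the F.~and M.~Riesz theorem with no hypothesis on the image boundary. For quasiconformal diffeomorphisms of $\Hn$ and their limits, with arbitrary dilatation, we show that subsets of a hypersurface of positive measure have images of positive measure. The Euclidean counterparts of these statements are false.
\end{abstract}

\section{Introduction}

Once a conformal mapping of the disc is known to extend to the boundary, the next question is what the extension does to length. The classical answer is due to F.~and M.~Riesz: if the image is bounded by a rectifiable Jordan curve, then the boundary correspondence and its inverse preserve null sets. For quasiconformal mappings of the plane this fails, by Beurling--Ahlfors~\cite{ba}. In $\R^m$, $m\ge3$, one half of the theorem was recovered by Gehring~\cite{ge}, see also Heinonen~\cite{he2}. The other half, known as Gehring's inverse absolute continuity problem, was disproved in $\R^3$ by Ntalampekos--Romney~\cite{nr}. In these theorems the finiteness of the boundary measure has to be assumed. Indeed, for every $K>1$ there are $K$-quasiconformal images of the sphere of dimension greater than $m-1$, such as the von Koch curves and the snowballs of David--Toro~\cite{dt}. Rectifiability follows if the dilatation tends to $1$ fast enough near the sphere, see Badger--Gill--Rohde--Toro~\cite{bgrt}.

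In the Heisenberg group, the theory of quasiconformal mappings is due to Kor\'anyi--Reimann~\cite{kr1,kr2}, who showed that there is an infinite dimensional supply of them with dilatation as close to $1$ as we please. Adamowicz--Warhurst~\cite{aw} initiated a study of the boundary behavior by means of prime ends and obtained theorems of Carath\'eodory, Koebe, Lindel\"of and Tsuji type. This was followed by a Koebe distortion theorem, see Adamowicz--F\"assler--Warhurst~\cite{afw}, and by a theory of Hardy spaces on the ball, see Adamowicz--F\"assler~\cite{af}. Balogh~\cite{ba1} showed that quasiconformal mappings can distort Hausdorff dimension, and Balogh--Tyson--Wildrick~\cite{btw} estimated how many cosets of a vertical subgroup can have their dimension raised. These results run parallel to the Euclidean ones. In this work we show that the parallel ends at the level of boundary measure: \emph{the Heisenberg group $\Hn$, $n\geq1$, has no snowballs of small dilatation}.

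In Section~\ref{sec-prelim} we fix the notation and introduce two classes of mappings. \emph{Flat} mappings are those which are close to a similarity at every location and scale. \emph{Smoothable} mappings are the limits of quasiconformal diffeomorphisms with a common bound for the dilatation. We also state two lemmas on smooth hypersurfaces, proved in the Appendix, which reduce our problems to the vertical plane $P=\R^n\times\R\subset\Hn$.

Section~\ref{sec-flat} contains the first of our two main arguments. With a flat mapping of $P$ we associate two complex martingales. They measure the same stretching and rotation, but with different homogeneities, and this is possible only if both have small quadratic variation. We conclude in Theorem~\ref{thm-flat} that the logarithm of the stretching satisfies a John--Nirenberg inequality with a large exponent. In Section~\ref{sec-smooth} we prove the same inequality, with some positive exponent, for smoothable mappings of any dilatation, see Theorem~\ref{thm-smooth}. The argument there comes from contact topology and rests on Chekanov's theorem on generating families.

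The main results are in Section~\ref{sec-boundary}. Let $Q=2n+2$ be the Hausdorff dimension of $\Hn$. We show that \emph{there is $K_0(n)>1$ such that the image of a compact smooth hypersurface under a $K_0$-quasiconformal mapping of $\Hn$ is Ahlfors $(Q-1)$-regular and rectifiable, and the mapping between the two surfaces is absolutely continuous in both directions, with $A_\infty$ bounds} (Theorem~\ref{thm-riesz}). The same holds for the boundary values of bounded mappings of small dilatation defined only on a smooth domain, for instance on the Heisenberg ball. Characteristic points are allowed. Furthermore, \emph{a smoothable mapping of any dilatation is bi-Lipschitz on all but an arbitrarily small part of every compact smooth hypersurface, and so it takes sets of positive $(Q-1)$-measure to sets of positive $(Q-1)$-measure} (Theorem~\ref{thm-gehring}). Thus Gehring's problem has a positive answer for these mappings. Finally, Example~\ref{ex-large} shows that a threshold $K_0$ is needed in Theorem~\ref{thm-riesz}.

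\section{Preliminaries}\label{sec-prelim}

In this section we collect the definitions and the known results used below. The letters $C$ and $c$ denote positive constants which may change from line to line, and smooth means $C^\infty$.

\subsection{The Heisenberg group $\Hn$}

We write $\Hn=\mathbb{C}^n\times\R$, $z=x+iy$, with the product
\[
 (z,t)(z',t')=(z+z',\,t+t'+2\,{\rm Im}\,(z\cdot\bar z')).
\]
The Heisenberg distance is $d(p,w)=\|p^{-1}w\|$, where $\|(z,t)\|=(|z|^4+t^2)^{1/4}$. Open balls $B(p,r)$, diameters and the Hausdorff measure $\Hau$ refer to $d$. The dilations are $\delta_r(z,t)=(rz,r^2t)$. We set
\[
 X_j=\bd_{x_j}+2y_j\bd_t,\quad Y_j=\bd_{y_j}-2x_j\bd_t,\quad \omega=dt+2(x\cdot dy-y\cdot dx),\quad \Theta=dz_1\wedge\dots\wedge dz_n.
\]
A \emph{contact diffeomorphism} is a smooth diffeomorphism $f$ with $f^*\omega=\lambda_f\omega$ for a function $\lambda_f$. Its horizontal differential $D_0f$ multiplies $d\omega$ by $\lambda_f$, so the singular values of $D_0f$ come in pairs with product $|\lambda_f|$.

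A \emph{similarity} $S$ is a composition of left translations, dilations, unitary rotations in $z$ and the reflection $(z,t)\mapsto(\bar z,-t)$. It multiplies distances by a factor $|S|$, and it is an affine map of $\R^{2n+1}$. For some $\theta\in\R$ we have
\begin{equation}\label{eq-sim}
 (S^*\Theta,\,S^*\omega)=(|S|^ne^{i\theta}\Theta,\,|S|^2\omega)\qquad\hbox{or}\qquad (S^*\Theta,\,S^*\omega)=(|S|^ne^{i\theta}\overline\Theta,\,-|S|^2\omega).
\end{equation}
The similarities and the inversion generate the group of \emph{M\"obius maps} of the sphere $\Hn\cup\{\infty\}$. The M\"obius maps which fix $\infty$ are the similarities. A M\"obius map is bi-Lipschitz on every compact subset of $\Hn$ on which it is finite.

We use the homogeneous subgroups $P=\{y=0\}$ and $W=\{y_1=0\}$. The group law of $P$ is addition. The measure $\Hau$ on $W$ is a constant multiple of Lebesgue measure.

\subsection{Quasiconformal, smoothable and flat mappings}

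An embedding $f$ of a domain is \emph{$K$-quasiconformal} if at every point $p$
\[
 \limsup_{r\to0}\frac{\max_{d(p,w)=r}d(f(p),f(w))}{\min_{d(p,w)=r}d(f(p),f(w))}\le K.
\]
For a contact diffeomorphism the left side is the ratio of the extreme singular values of $D_0f$, and hence $\|D_0f\|^2\le K|\lambda_f|$. An injective map $f$ is \emph{$(H,\ga)$-quasisymmetric} if
\begin{equation}\label{eq-qs}
 H^{-1}s^{1+\ga}\le\frac{d(f(p),f(w))}{d(f(p),f(w'))}\le Hs^{1/(1+\ga)}\qquad\hbox{whenever } 0<s=\frac{d(p,w)}{d(p,w')}\le1.
\end{equation}
We need the following two facts. See \cite{kr2}, in particular Theorem F, together with \cite[Chapters 10, 11]{he1} and the Liouville theorem of \cite{kr1,cap}.
\begin{itemize}
\item[(Q1)] A $K$-quasiconformal homeomorphism of $\Hn$ is $(H,\ga)$-quasisymmetric with $H,\ga$ depending only on $n,K$. Those which fix $0$ and give diameter $1$ to a fixed bounded set form a precompact subset of the homeomorphism group of $\Hn$, with the topology of locally uniform convergence.
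\item[(Q2)] Let $f_j$ be $K_j$-quasiconformal embeddings of a domain into the sphere $\Hn\cup\{\infty\}$, with $K_j\to1$. If the images of three fixed points stay separated, then a subsequence converges locally uniformly to a M\"obius map.
\end{itemize}

\begin{defn}
A homeomorphism of $\Hn$ is \emph{$K$-smoothable} if it is a locally uniform limit of $K$-quasiconformal contact diffeomorphisms of $\Hn$.
\end{defn}

Such a map satisfies \eqref{eq-qs} with the constants of (Q1). The next definition is modeled on Tukia--V\"ais\"al\"a~\cite{tv}.

\begin{defn}
Let $E\subset\Hn$. A map $g:E\to\Hn$ is \emph{$\ep$-flat} if for all $p\in E$ and $r>0$ there is a similarity $S$ such that
\begin{equation}\label{eq-flat}
 d(S^{-1}g(w),w)\le\ep r\qquad\hbox{for } w\in E\cap B(p,r).
\end{equation}
\end{defn}

By the triangle inequality, \eqref{eq-flat} gives
\begin{equation}\label{eq-dist}
 \bigl|\,|S|^{-1}d(g(w),g(w'))-d(w,w')\bigr|\le2\ep r\qquad\hbox{for } w,w'\in E\cap B(p,r).
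\end{equation}

\begin{observ}\label{obs-flat}
{\rm(a)} If $\ep$ is small and $E$ is bounded and connected, then an $\ep$-flat map of $E$ extends to a $2\ep$-flat map of $\overline E$, and the extension is $(C,C\ep)$-quasisymmetric. The quasisymmetry also holds for unbounded connected $E$.

{\rm(b)} For each $\ep>0$ there is $K=K(n,\ep)>1$ such that every $K$-quasiconformal homeomorphism of $\Hn$ is $\ep$-flat.
\end{observ}

\begin{proof}
(a) By \eqref{eq-dist} the map is injective, and for $s\in[1/2,1]$ the quotient in \eqref{eq-qs} equals $s(1+O(\ep))$. Since $E$ is connected, it contains points at all the distances $2^{-k}d(p,w')$ from $p$. Multiplying the consecutive quotients gives \eqref{eq-qs} with $\ga=C\ep$. So for bounded $E$ the map is uniformly continuous, and \eqref{eq-flat} and \eqref{eq-qs} pass to the closure.

(b) By composing with similarities we may take $B(p,r)=B(0,1)$ and normalize as in (Q1). By (Q1) and (Q2), a sequence of normalized maps with $K\to1$ subconverges to a M\"obius map fixing $\infty$, that is, to a similarity.
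\end{proof}

\subsection{Smooth hypersurfaces}

Let $\Sigma\subset\Hn$ be a compact smooth hypersurface without boundary and let $\sigma$ be the restriction of $\Hau$ to $\Sigma$. Fix a smooth function $\rho$ with $\Sigma=\{\rho=0\}$ and $d\rho\ne0$ on $\Sigma$, and let $\tau=|\nabla_0\rho|$ be the length of its horizontal gradient. The function $\tau$ is Lipschitz on $\Sigma$ with respect to $d$, and it vanishes exactly at the characteristic points. The following two lemmas are proved in the Appendix.

\begin{lem}\label{lem-chart}
For every $0<\ep\le1/2$ there is $\vartheta>0$ with the following property. If $p\in\Sigma$ and $0<r\le\vartheta\tau(p)$, then there is a contact diffeomorphism $\varphi$ of $\Hn$ with $\varphi(0)=p$ such that:
\begin{itemize}
\item[(a)] for each $w$ there is a similarity $T_w$ with $|T_w|=r$ and $d(\varphi(w'),T_ww')\le\ep r\,d(w,w')$ for all $w'$;
\item[(b)] a point $w\in B(0,20n)$ belongs to $W$ if and only if $\varphi(w)\in\Sigma$.
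\end{itemize}
In particular $\varphi$ multiplies distances by factors between $r/2$ and $2r$, and it is $4$-quasiconformal.
\end{lem}

\begin{lem}\label{lem-measure}
For $p\in\Sigma$ and $0<r\le2\diam\Sigma$ we have $\sigma(B(p,r))\approx r^{Q-1}$ and
\begin{equation}\label{eq-thin}
 \sigma(B(p,r)\cap\{\tau\le s\})\le Cs^2r^{Q-3}\qquad\hbox{for all } s>0.
\end{equation}
\end{lem}

For an $(H,\ga)$-quasisymmetric map $f:\Sigma\to\Hn$ and $0<r\le\diam\Sigma$ we define the \emph{stretching} and its maximal oscillation by
\[
 a_f(p,r)=\frac{\diam f(\Sigma\cap B(p,r))}{r},\qquad N_rf(p)=\sup_{0<s\le r}\left|\log\frac{a_f(p,s)}{a_f(p,r)}\right|.
\]
By Lemma~\ref{lem-measure} the set $\Sigma\cap B(p,r)$ has diameter comparable to $r$. Hence \eqref{eq-qs} gives
\begin{gather}
 \frac{\diam f(A)}{\diam A}\approx a_f(p,r)\qquad\hbox{if } A\subset\Sigma\cap B(p,Cr)\hbox{ and }\diam A\ge r/C,\label{eq-comp}\\
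 \left|\log\frac{a_f(p,s)}{a_f(p,r)}\right|\le C+\ga\log\frac rs\qquad\hbox{for } 0<s\le r.\label{eq-holder}
\end{gather}

\subsection{Dyadic cubes in the vertical plane}

Let $I_0=[-\frac12,\frac12)^{n+1}\subset P$. We obtain the $2^{n+2}$ \emph{children} of a cube by cutting each $x$-side into two and the $t$-side into four equal parts. By a \emph{cube} we mean $I_0$ or one of its descendants. A cube $I$ with center $c_I$ and $x$-side $\ell=\ell(I)$ has Lebesgue measure $|I|=\ell^{n+2}$, and
\[
 P\cap B(c_I,\ell/2)\subset I\subset B(c_I,n\ell).
\]
For a quasisymmetric map $g$ defined on $I_0$ we put
\[
 u_g(I)=\log\frac{\diam g(I)}{\diam I},\qquad Mg(w)=\sup_{I\ni w}|u_g(I)-u_g(I_0)|.
\]
We shall use the John--Nirenberg argument in the following form.

\begin{lem}\label{lem-jn}
Let $b>0$. Suppose that $|u_g(J)-u_g(I)|\le b$ whenever $J$ is a child of $I$, and that for every cube $I$ the union of the cubes $J\subset I$ with $|u_g(J)-u_g(I)|>b$ has measure at most $|I|/4$. Then $\int_{I_0}\exp(Mg/2b)\le9$.
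\end{lem}

\begin{proof}
The maximal cubes $J\subset I_0$ with $|u_g(J)-u_g(I_0)|>b$ satisfy $|u_g(J)-u_g(I_0)|\le2b$. Repeating the selection inside each of them, we get $|\{Mg>2kb\}|\le4^{-k}$. Finally, $\sum_{k\ge0}e^{k+1}4^{-k}<9$.
\end{proof}

\section{Flat mappings of the vertical plane}\label{sec-flat}

In this section we prove that a flat mapping cannot snowflake $P$. Throughout, $g:P\cap B(0,10n)\to\Hn$ is $\ep$-flat, $\ep$ is small, and all constants depend only on $n$. No contact condition or differentiability is imposed on $g$.

\subsection{Two martingales}

For each cube $I$ let $S_I$ be a similarity satisfying \eqref{eq-flat} for the ball $B(c_I,4n\ell(I))$. By \eqref{eq-dist},
\begin{equation}\label{eq-ratio}
 u_g(I)=\log|S_I|+O(\ep),\qquad\hbox{and}\qquad |S_J|=|S_I|(1+O(\ep))\ \hbox{ if $J$ is a child of $I$.}
\end{equation}
The forms $\Theta$ and $\Theta\wedge\omega$ are both closed, since $d\omega=4\sum dx_j\wedge dy_j$ has type $(1,1)$ and so $\Theta\wedge d\omega=0$. The second form belongs to the middle of Rumin's complex~\cite{ru}. We use these forms to define two additive functions of cubes.

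\begin{lem}\label{lem-mart}
There are complex numbers $A(I)$, $B(I)$, defined for all cubes $I$, such that:
\begin{itemize}
\item[(a)] $A(I)$ is the mean of $A(J)$ over the children $J$ of $I$, and similarly for $B$;
\item[(b)] $A(I)=|S_I|^ne^{i\theta_I}(1+O(\ep))$ and $B(I)=\pm|S_I|^{n+2}e^{i\theta_I}(1+O(\ep))$, where $\theta_I$ and the sign are given by \eqref{eq-sim} for $S_I$;
\item[(c)] $A(J)/A(I)=1+O(\ep)$ and $B(J)/B(I)=1+O(\ep)$ if $J$ is a child of $I$.
\end{itemize}
\end{lem}

\begin{proof}
Fix an even function $\chi\in C_0^\infty(P\cap B(0,1))$ with integral $1$. Regarding $g$ as a map into $\R^{2n+1}$, set
\[
 G(w,s)=\int_Pg(w+\delta_sw')\chi(w')\,dw',\qquad (w,s)\in\overline{I_0}\times(0,1].
\]
This map is smooth. On its domain consider the closed $(n+1)$-forms
\[
 \alpha=G^*\Theta\wedge dt,\qquad \beta=G^*(\Theta\wedge\omega),
\]
where $t$ in the first formula is the last coordinate of $w$.

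Let $J$ be a cube of side $\ell$ and let $T_J(w)=c_J+\delta_\ell w$, regarded as a similarity of $\Hn$. The map $T_J^{-1}S_J^{-1}gT_J$ moves the points of $P\cap B(0,4n)$ by $O(\ep)$ in the distance $d$, and therefore also in the Euclidean distance. Since similarities are affine, its mollification is
\[
 G_J(w,s)=T_J^{-1}S_J^{-1}G(T_Jw,\ell s).
\]
The mollification of the inclusion $P\subset\Hn$ is the projection $(w,s)\mapsto w$. Hence $G_J$ is $O(\ep)$-close to this projection in $C^1(\overline{I_0}\times[\frac12,1])$. For the projection, both forms equal $dx_1\wedge\dots\wedge dx_n\wedge dt$. This form has integral $1$ over $I_0\times\{1\}$ and vanishes on $\bd I_0\times[\frac12,1]$. Undoing the normalization by \eqref{eq-sim}, we obtain
\begin{equation}\label{eq-top}
 \int_{J\times\{\ell\}}\alpha=|S_J|^ne^{i\theta_J}|J|(1+O(\ep)),\qquad
 \int_{J\times\{\ell\}}\beta=\pm|S_J|^{n+2}e^{i\theta_J}|J|(1+O(\ep)),
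\end{equation}
and, for every face $F$ of $J$,
\begin{equation}\label{eq-side}
 \Bigl|\int_{F\times[\ell/2,\ell]}\alpha\Bigr|\le C\ep|S_J|^n|J|,\qquad
 \Bigl|\int_{F\times[\ell/2,\ell]}\beta\Bigr|\le C\ep|S_J|^{n+2}|J|.
\end{equation}

Now fix $I$ and let $s_k=2^{-k}\ell(I)$. By Stokes' theorem, the integrals of $\beta$ over $I\times\{s_k\}$ and $I\times\{s_{k+1}\}$ differ by its integral over $\bd I\times[s_{k+1},s_k]$. This set consists of pieces as in \eqref{eq-side}, belonging to the cubes $J\subset I$ of side $s_k$ which touch $\bd I$. These cubes have total measure at most $C2^{-k}|I|$, and $|S_J|\le(1+C\ep)^k|S_I|$ by \eqref{eq-ratio}. So the difference is at most
\[
 C\ep\,2^{-k}(1+C\ep)^{(n+2)k}|S_I|^{n+2}|I|,
\]
and for small $\ep$ the sum over $k$ is at most $C\ep|S_I|^{n+2}|I|$. The same argument applies to $\alpha$, with the exponent $n$. Thus the limits
\[
 A(I)=\lim_{k\to\infty}\frac1{|I|}\int_{I\times\{2^{-k}\}}\alpha,\qquad B(I)=\lim_{k\to\infty}\frac1{|I|}\int_{I\times\{2^{-k}\}}\beta
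\]
exist, and (b) follows from \eqref{eq-top}. Property (a) is the additivity of the integral. The numbers $A$, $B$ do not depend on the choice of the similarities. For a child $J$ of $I$ we may take $S_J=S_I$ at the cost of doubling $\ep$, and so (b) implies (c).
\end{proof}

\subsection{The exponential estimate}

Part (b) of Lemma~\ref{lem-mart} says that $B$ stays close to $\pm|A|^{2/n}A$. We exploit the nonlinearity of this relation with a Bellman function. For a child $J$ of $I$ write
\[
 \frac{A(J)}{A(I)}=1+a(J),\qquad \frac{B(J)}{B(I)}=1+b(J),\qquad v(J)=|a(J)|^2+|b(J)|^2.
\]

\begin{lem}\label{lem-bellman}
For every cube $I$ we have $\sum_{J\subsetneq I}v(J)|J|\le C\ep|I|$.
\end{lem}

\begin{proof}
Let $\kappa=(n+2)/n>1$ and define on cubes
\[
 D=\kappa\log|A|-\log|B|,\qquad \Psi=\tfrac12{\rm Arg}\,\bigl((B/A)^2\bigr),
\]
with the principal value of the argument. By Lemma~\ref{lem-mart}(b), both $D$ and $\Psi$ are $O(\ep)$. Fix $I$. Let $\mathbb E$ denote the mean over its children, and let $\Delta$ denote the value at a child minus the value at $I$. Write $a=a_1+ia_2$ and $b=b_1+ib_2$. Then $\mathbb Ea=\mathbb Eb=0$ and $a,b=O(\ep)$. Moreover,
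\[
 \Delta D={\rm Re}\,[\kappa\log(1+a)-\log(1+b)],\qquad \Delta\Psi={\rm Im}\,[\log(1+b)-\log(1+a)].
\]
Expanding the logarithms gives $\mathbb E\Delta\Psi=O(\mathbb Ev)$ and
\[
 \mathbb E\Delta D=\tfrac12\mathbb E\bigl[\kappa(a_2^2-a_1^2)+b_1^2-b_2^2\bigr]+O(\ep\mathbb Ev).
\]
Since $\Delta(D^2)=2D(I)\Delta D+(\Delta D)^2$, and similarly for $\Psi$, we also get
\[
 \mathbb E\Delta(D^2+\Psi^2)=\mathbb E\bigl[(\kappa a_1-b_1)^2+(a_2-b_2)^2\bigr]+O(\ep\mathbb Ev).
\]
The second quadratic form is nonnegative and vanishes exactly when $b_1=\kappa a_1$ and $b_2=a_2$. On this subspace the first one equals
\[
 \tfrac12(\kappa^2-\kappa)a_1^2+\tfrac12(\kappa-1)a_2^2,
\]
which is positive definite. Hence, for a sufficiently large $C_1=C_1(n)$, the first form plus $C_1$ times the second is positive definite on $\R^4$. For small $\ep$ the function $\Phi=D+C_1(D^2+\Psi^2)$ therefore satisfies
\[
 \mathbb E\Delta\Phi\ge c\,\mathbb Ev,\qquad |\Phi|\le C\ep.
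\]
We multiply the first inequality by the measure of the cube and sum over any finite number of generations below $I$. The left side telescopes, and the second inequality bounds it by $C\ep|I|$.
\end{proof}

\begin{thm}\label{thm-flat}
There are $\ep_0,c>0$ depending only on $n$ such that every $\ep$-flat map $g:P\cap B(0,10n)\to\Hn$ with $0<\ep\le\ep_0$ satisfies
\[
 \int_{I_0}\exp\bigl(c\,\ep^{-1/2}Mg\bigr)\le9.
\]
\end{thm}

\begin{proof}
Fix $I$, and for $w\in I$ let $I=J_0\supset J_1\supset\dots$ be the cubes containing $w$. By \eqref{eq-ratio} and Lemma~\ref{lem-mart}(b),
\[
 n\,|u_g(J_k)-u_g(I)|\le\Bigl|\log\Bigl|\frac{A(J_k)}{A(I)}\Bigr|\Bigr|+C\ep\le\Bigl|\sum_{j=1}^k{\rm Re}\,a(J_j)\Bigr|+\sum_{j\ge1}v(J_j)+C\ep.
\]
With respect to the normalized measure on $I$, the first sum on the right is a martingale in $k$. By Lemma~\ref{lem-bellman} its second moment is at most $C\ep$, and the second sum has mean at most $C\ep$. The inequalities of Kolmogorov and Markov now give the hypotheses of Lemma~\ref{lem-jn} with $b=C\sqrt\ep$.
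\end{proof}

\begin{rem}
For a mapping of a Euclidean line into the plane only the martingale $A$ is present, and its argument may perform a random walk. This is what happens along the von Koch curve. In $\Hn$ the second martingale forbids it.
\end{rem}

\section{Smoothable mappings and generating families}\label{sec-smooth}

In this section the dilatation is arbitrary. We show that a contact diffeomorphism has conformal factor of the expected size on a definite part of every cube. We then pass to an exponential estimate by a stopping time argument. The minimax selection of a critical value used below goes back to Chaperon, Sikorav and Viterbo, see~\cite{vi}. For other results on conformal factors and uniform limits of contact diffeomorphisms see Usher~\cite{us}.

\subsection{Generating families}

In the coordinates $x$, $\eta=4y$, $u=t+2x\cdot y$ we have $\omega=du-\eta\cdot dx$. Thus $\Hn$ is the space of $1$-jets of functions on $\R^n$. Here $P=\{\eta=0\}$, and $u=t$ on $P$.

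A smooth function $F(x,\xi)$, $\xi\in\R^N$, is a \emph{generating family} of a Legendrian submanifold $\Lambda$ if $0$ is a regular value of $\bd_\xi F$ and the map $(x,\bd_xF,F)$ takes $\{\bd_\xi F=0\}$ diffeomorphically onto $\Lambda$. The critical points of $F$ then correspond to the points of $\Lambda\cap P$, and the critical values are their $u$-coordinates. We only meet compact Legendrians, so we may replace the base $\R^n$ by a large flat torus. We use the following theorem of Chekanov~\cite{ch}, in the form given by Sabloff--Traynor~\cite[Proposition 3.14]{st}.

\begin{thm}[\cite{ch,st}]\label{thm-chek}
Let $\Lambda_s$ be a smooth isotopy of closed Legendrian submanifolds in the $1$-jet space of a closed manifold. Suppose that the initial one has a generating family $F$ which equals a nonzero linear function of $\xi$ outside a compact set. Then there is a smooth path of generating families $F_s$ of $\Lambda_s$ which, outside a compact set, all agree with the sum of $F$ and a nondegenerate quadratic form in additional variables.
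\end{thm}

In particular $|\nabla F_s|$ is bounded below outside a compact set, so Morse theory applies to $F_s$. We shall start from the standard Legendrian sphere
\[
 L=\bigl\{(x,\eta,u)=(x,\,2\xi x,\,-\tfrac23\xi^3):\ |x|^2+\xi^2=1\bigr\}.
\]
It is generated by $\xi^3/3-(1-|x|^2)\xi$, which can be modified away from the unit ball so as to equal $\xi$ outside a compact set.

The image of $L$ under any contact diffeomorphism of $\Hn$ is Legendrian isotopic to $L$. Indeed, after a translation the diffeomorphism fixes $0$, and conjugation by $\delta_s$, $s\to0$, joins it smoothly to a graded automorphism. The graded automorphisms form a group with two components, which contain the identity and $(x,\eta,u)\mapsto(x,-\eta,-u)$, respectively. Both of these preserve $L$.

\subsection{The conformal factor on the vertical plane}

\begin{lem}\label{lem-key}
There is $\ep_1=\ep_1(n)>0$ with the following property. Let $h$ be a $K$-quasiconformal contact diffeomorphism of $\Hn$ such that $h$ and $h^{-1}$ move the points of $B(0,3)$ by at most $\ep_1$. Then, for some $c=c(n,K)>0$,
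\[
 |\{w\in P\cap B(0,3):\ c\le|\lambda_h(w)|\le4\}|\ge c.
\]
\end{lem}

\begin{proof}
Let $b=1/100$. For $|v|\le b$ and $0\le s\le b$ let $L_{v,s}\subset B(0,2)$ be the translate of $L$ by $(v,0,s)$ in the coordinates $(x,\eta,u)$, and let $\Lambda_{v,s}=h^{-1}(L_{v,s})$. The part $\{\xi\ge1/\sqrt2\}$ of $L$, or of a translate, will be called the \emph{cap}. The coordinate $\eta$ maps the cap homeomorphically onto the closed unit ball, and diffeomorphically in the interior.

On $L$ we have $\eta=0$ only at the center of the cap, where $u=-2/3$, at the opposite pole, where $u=2/3$, and on the equator, where $u=0$. Hence, if $\ep_1$ is small, every $w\in\Lambda_{v,s}$ with $|\eta(w)|\le\ep_1$ satisfies one of the following:
\begin{equation}\label{eq-alt}
 \begin{aligned}
 &h(w)\hbox{ lies in the interior of the cap and } |u(w)-s+\tfrac23|<b/4;\\
 &h(w)\hbox{ lies outside the cap and } u(w)>-\tfrac1{10}.
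 \end{aligned}
\end{equation}

\emph{Step 1: a critical value.} Fix $v$. By Theorem~\ref{thm-chek} and the remarks following it, the Legendrians $\Lambda_{v,s}$, $0\le s\le b$, have a smooth path of generating families $F_s$. By \eqref{eq-alt} there are no critical values near $-1$ or $-1/3$. Consider the homology groups
\[
 V_s(e)=H_*(\{F_s\le e\},\{F_s\le-1\};\mathbb Z_2),\qquad -1\le e\le-\tfrac13.
\]
We claim that $V_s(-1/3)\ne0$. Let $\eta_0$ be a very small regular value of $\eta$ on $\Lambda_{v,s}$. Subtract from $F_s$ the function $\eta_0\cdot x$, cut off outside a ball containing the projection of $\Lambda_{v,s}$. This does not change $V_s(-1/3)$ up to isomorphism. The new function is Morse, and its critical points correspond to the points of $\Lambda_{v,s}$ with $\eta=\eta_0$. By \eqref{eq-alt}, those with critical value in $(-1,-1/3)$ correspond to the solutions of $\eta\circ h^{-1}=\eta_0$ in the cap. On the cap, $\eta\circ h^{-1}$ is uniformly close to $\eta$, so it has degree $\pm1$ over $\eta_0$. The number of these critical points is therefore odd. So $V_s(-1/3)$ has odd Euler characteristic, which proves the claim.

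Define
\[
 e(s)=\inf\{e:\ V_s(e)\to V_s(-1/3)\hbox{ is not the zero map}\}.
\]
By the deformation lemma, $e(s)$ is a critical value of $F_s$ in $(-1,-1/3)$. For $s'$ near $s$, the inclusions of sublevel sets give $|e(s)-e(s')|\le\sup|F_s-F_{s'}|$, so $e$ is Lipschitz. By \eqref{eq-alt} we have $|e(s)-s+2/3|<b/4$, and thus
\begin{equation}\label{eq-growth}
 \int_0^be'(s)\,ds\ge b/2.
\end{equation}

\emph{Step 2: its derivative.} The interior of the cap of $L$ is a graph $x=x_0(\eta)$, $u=u_0(\eta)$ over $\{|\eta|<1\}$. Its translates are the fibers of the map
\[
 \pi(x,\eta,u)=(v,s)=(x-x_0(\eta),\,u-u_0(\eta)).
\]
Since $L$ is Legendrian, $du_0=\eta\cdot dx_0$, and so
\begin{equation}\label{eq-omega}
 \omega=ds-\eta\cdot dv.
\end{equation}
Let $U=P\cap B(0,3)$. We have $|\eta|\le1/2$ on $h(U)$, so $\Pi=\pi\circ h:U\to\R^{n+1}$ is defined and smooth. For our parameters $(v,s)$ the sets $\Pi^{-1}(v,s)$ lie in a fixed compact subset of $U$. By \eqref{eq-alt}, $e(s)=t(w)$ for some $w\in\Pi^{-1}(v,s)$.

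Suppose that $(v,s)$ is a regular value of $\Pi$ and that $e'(s)$ exists. For $s'$ near $s$, the set $\Pi^{-1}(v,s')$ consists of finitely many smooth branches. One of them, $w(s')$, satisfies $e(s')=t(w(s'))$ along a sequence $s'\to s$. Since $\omega=dt$ on $P$, formula \eqref{eq-omega} gives
\[
 e'(s)=\omega(\dot w)=\frac{\omega(h_*\dot w)}{\lambda_h(w)}=\frac1{\lambda_h(w)}.
\]
By Sard's theorem, for almost every $v$ this applies to almost every $s$. For such $v$ and $s$,
\[
 e'(s)\le\frac14+\sum_{w\in U'\cap\Pi^{-1}(v,s)}\frac1{|\lambda_h(w)|},\qquad\hbox{where } U'=\{w\in U:|\lambda_h(w)|\le4\}.
\]

\emph{Step 3: integration.} We insert this bound in \eqref{eq-growth} and integrate over $v$. Only the sum on the right has to be measurable in $v$. The area formula yields
\[
 c(n)\le\int_{U'}\frac{|\det D\Pi|}{|\lambda_h|}.
\]
By \eqref{eq-omega}, $dv_1\wedge\dots\wedge dv_n\wedge ds=dv_1\wedge\dots\wedge dv_n\wedge\omega$, and $h^*\omega=\lambda_h\,dt$ on $P$. Hence $\det D\Pi=\lambda_h\det\bd_x(v\circ h)$. The function $v$ depends only on $z$ and has bounded derivative where $|\eta|\le1/2$, while $\bd_{x_j}=X_j$ on $P$. Therefore
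\[
 |\det D\Pi|\le C|\lambda_h|\,\|D_0h\|^n\le CK^{n/2}|\lambda_h|^{1+n/2}.
\]
We conclude that $\int_{U'}|\lambda_h|^{n/2}\ge c(n)K^{-n/2}$. The points where $|\lambda_h|$ is below a small constant contribute at most half of this bound, and the lemma follows.
\end{proof}

Compactness removes the assumption that the map is close to the identity.

\begin{lem}\label{lem-cube}
There are $C_0,c_0>0$ depending only on $n,K$ such that for every $K$-quasiconformal contact diffeomorphism $g$ of $\Hn$ and every cube $I$,
\[
 \bigl|\{w\in I:\ |\tfrac12\log|\lambda_g(w)|-u_g(I)|\le C_0\}\bigr|\ge c_0|I|.
\]
\end{lem}

\begin{proof}
Let $\mathcal F$ be the family of $K$-quasiconformal contact diffeomorphisms which fix $0$ and map $\delta_6I_0$ to a set of diameter $1$. By (Q1) it is precompact in the homeomorphism group. So there are finitely many $g_1,\dots,g_N\in\mathcal F$ such that each $\tilde g\in\mathcal F$ can be written as $g_j\circ h$, where $h$ and $h^{-1}$ move the points of $B(0,3)$ by at most $\ep_1$. The map $h$ is $K^2$-quasiconformal and $\lambda_{\tilde g}=(\lambda_{g_j}\circ h)\lambda_h$. The finitely many functions $\log|\lambda_{g_j}|$ are bounded on $B(0,4)$. By Lemma~\ref{lem-key}, $|\log|\lambda_{\tilde g}||\le C$ on a subset of $P\cap B(0,3)$ of measure at least $c$.

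Apply this to $\tilde g=S^{-1}gT$, where $T(w)=c_I\,\delta_{\ell(I)/6}w$ and $S$ is a similarity with $S(0)=g(c_I)$ and $|S|=\diam g(I)$. Then $\tilde g\in\mathcal F$, $T(P\cap B(0,3))\subset I$, and $\frac12\log|\lambda_{\tilde g}|$ differs from $\frac12\log|\lambda_g\circ T|-u_g(I)$ by a constant depending only on $n$.
\end{proof}

\begin{thm}\label{thm-smooth}
For every $K\ge1$ there is $q=q(n,K)>0$ such that every $K$-smoothable map $g$ satisfies
\[
 \int_{I_0}\exp(q\,Mg)\le9.
\]
\end{thm}

\begin{proof}
The numbers $u_g(I)$ converge under locally uniform convergence. By Fatou's lemma we may thus assume that $g$ is a $K$-quasiconformal contact diffeomorphism. By (Q1) we may enlarge $C_0$ so that $|u_g(J)-u_g(I)|\le C_0$ when $J$ is a child of $I$.

We argue as in Ottaviani's maximal inequality. Fix $I$. For $m\ge1$ let $E_m$ be the union of the maximal cubes $J\subset I$ with $|u_g(J)-u_g(I)|>4mC_0$. These cubes satisfy $|u_g(J)-u_g(I)|\le(4m+1)C_0$. Applying Lemma~\ref{lem-cube} to each of them, we find a subset of $E_m$ of measure at least $c_0|E_m|$ on which
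\[
 (4m-1)C_0<\bigl|\tfrac12\log|\lambda_g|-u_g(I)\bigr|\le(4m+2)C_0.
\]
For different $m$ these subsets are disjoint, so $c_0\sum_m|E_m|\le|I|$. The sets $E_m$ decrease, and hence $|E_m|\le|I|/(c_0m)$. Lemma~\ref{lem-jn} applies with $b=4C_0\lceil4/c_0\rceil$.
\end{proof}

\section{Boundary behavior of quasiconformal mappings in $\Hn$}\label{sec-boundary}

We now combine the previous results. We prove four theorems:
\begin{itemize}
\item a Carath\'eodory theorem with flat boundary values (Theorem~\ref{thm-cara}),
\item a John--Nirenberg theorem for the stretching along a hypersurface (Theorem~\ref{thm-main}),
\item an answer to Gehring's problem for smoothable mappings (Theorem~\ref{thm-gehring}),
\item the F.~and M.~Riesz theorem and the rectifiability of quasispheres (Theorem~\ref{thm-riesz}).
\end{itemize}

\medskip
{\bf The Carath\'eodory theorem}
\medskip

Recall that a domain $\Om$ is \emph{uniform} if any two points of $\Om$ are joined by a curve of length at most a constant times their distance, along which the distance to $\bd\Om$ is at least a constant times the length of the shorter remaining subarc. Bounded smooth domains in $\Hn$ are uniform, by Monti--Morbidelli~\cite{mm}. For a bounded uniform domain there is $A\ge2$ with the following property.
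\begin{itemize}
\item[(U)] For $p\in\Om$ and $0<r\le2\diam\Om$ there is $p'\in\Om$ such that each $w\in\Om\cap B(p,r)$ is joined to $p'$ by an $A$-Lipschitz path $\zeta:[0,r]\to\Om$ with $\zeta(0)=w$, $\zeta(r)=p'$ and $\dist(\zeta(s),\bd\Om)\ge s/A$.
\end{itemize}
Indeed, take for $p'$ the midpoint of a uniform curve from $p$ to a point at distance $r/5$ from $p$, and for $\zeta$ a uniform curve from $w$ to $p'$.

The next result is a version of the stability in Liouville's theorem, due in $\R^m$ to Reshetnyak; see Isangulova~\cite{is} for the Heisenberg group. We need it at all scales up to the boundary, and so we include a proof.

\begin{thm}\label{thm-cara}
Let $\Om\subset\Hn$ be a bounded uniform domain and $\ep>0$. There is $K=K(\Om,\ep)>1$ such that for every $K$-quasiconformal map $f:\Om\to\Hn$ there is a M\"obius map $\mu$ for which $g=\mu\circ f$ extends to an $\ep$-flat embedding of $\overline\Om$ into $\Hn$. If $f$ is bounded, then $\mu^{-1}$ is bi-Lipschitz on $g(\overline\Om)$, and $f$ extends to a homeomorphism of $\overline\Om$ onto $\overline{f(\Om)}$.
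\end{thm}

\begin{proof}
Let $\ep'>0$ be small. For a quasiconformal embedding $g$ of $\Om$ into the sphere, call a ball $B(p,s)\subset\Om$ \emph{good} if there is a similarity $S$ with $d(S^{-1}g(w),w)\le\ep's$ on $B(p,s/2)$.

\emph{Step 1: passing to smaller balls.} If $\ep'$ is small in terms of $A$, then the M\"obius maps which move the points of $B(0,1/2)$ by at most $\ep'$ form a compact family of maps which are finite and smooth on $B(0,A^2+2)$. Their Pansu differentials are similarities. So there is $R\ge2$ such that each of them satisfies the condition for goodness, with $\ep'/2$ in place of $\ep'$, on every ball of radius $1/R$ centered in $\overline{B(0,A^2)}$.

Let $B(p,s)\subset\Om$ with $ARs\le2\diam\Om$, and take $p'$ from (U) with $r=ARs$. Then $B(p',Rs)\subset\Om$ and $d(p,p')\le A^2Rs$. We claim that if $g$ is $K$-quasiconformal with $K$ close enough to $1$, and $B(p',Rs)$ is good, then $B(p,s)$ is good.

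Otherwise there is a sequence of counterexamples $g_j$ with $K_j\to1$. Normalize by similarities so that $B(p',Rs)=B(0,1)$ and the associated $S$ is the identity. The paths from $p$ to $p'$ given by (U) stay at distance at least $s/(2A^2)$ from the boundary, and a subsequence of them converges uniformly. Consider the union of a thin neighborhood of the limit path with the balls of radii $3/4$ and $3/(4R)$ about its ends. This is a domain on which $g_j$ is defined for large $j$. By (Q2) a subsequence converges there to a M\"obius map of the family above. So $B(p,s)$ is good for large $j$, a contradiction.

\emph{Step 2: all balls are good.} Let $s_0=2\diam\Om/(AR)$. Any triple of distinct points can be sent by a M\"obius map to $0$, $\infty$ and a point of $\bd B(0,1)$. By (Q2), if $K$ is close to $1$, there is thus a M\"obius map $\mu$ such that $g=\mu\circ f$ is $\ep's_0$-close to the identity on the compact set $\{w\in\Om:\dist(w,\bd\Om)\ge s_0/2\}$. Then all balls in $\Om$ of radius at least $s_0$ are good. By Step 1 and induction, all balls in $\Om$ are good. In particular $g$ omits $\infty$.

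\emph{Step 3: flatness.} It suffices to verify \eqref{eq-flat} for $p\in\Om$ and $r\le2\diam\Om$. Let $w\in\Om\cap B(p,r)$ and take $p'$, $\zeta$ from (U). Put $\nu=1-1/(10A^2)$, $p_k=\zeta(\nu^kr)$ and $s_k=\nu^kr/A$. Then $B(p_k,s_k)\subset\Om$ and $d(p_k,p_{k+1})\le s_k/10$. Let $S_k$ be the similarity of the good ball $B(p_k,s_k)$. We may choose $S_0$ independently of $w$.

Both $S_k$ and $S_{k+1}$ approximate $g$ on $B(p_k,s_k/4)$. So $|S_{k+1}|=|S_k|(1+O(\ep'))$, and $S_k^{-1}S_{k+1}$ moves the points of this ball by $O(\ep's_k)$. For small $\ep'$ the first fact gives
\[
 d(S_0^{-1}g(p_k),S_0^{-1}g(p_{k+1}))\le(1+C\ep')^ks_k\le\nu^{k/2}r.
\]
Since $p_k\to w$, we can fix $N=N(A,\ep)$ such that
\[
 d(S_0^{-1}g(w),S_0^{-1}g(p_N))+d(p_N,w)\le\ep r/4.
\]
A similarity which is close to the identity on the unit ball is close to it on any fixed bounded set. For fixed $N$, the second fact therefore gives $d(S_0^{-1}g(p_N),p_N)\le\ep r/4$ if $\ep'$ is small enough. Thus $g$ is $\ep/2$-flat on $\Om$, and Observation~\ref{obs-flat}(a) provides the extension.

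If $f=\mu^{-1}\circ g$ is bounded, then $\mu^{-1}$ is finite on the compact set $g(\overline\Om)$. The last assertion follows.
\end{proof}

\medskip
{\bf The John--Nirenberg theorem}
\medskip

The logarithm of the Jacobian of a quasiconformal mapping belongs to BMO, by a theorem of Reimann which was extended to $\Hn$ in~\cite{kr2}. The following estimate is a counterpart of this fact on a hypersurface.

\begin{thm}\label{thm-main}
Let $\Sigma\subset\Hn$ be a compact smooth hypersurface. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $q>0$ is arbitrary and $f$ is a $K$-quasiconformal homeomorphism of $\Hn$, where $K=K(n,q)>1$ is close enough to $1$;
\item[(b)] $q>0$ is arbitrary, $\Sigma$ bounds a bounded domain $\Om$, and $f$ is the boundary extension of a bounded $K$-quasiconformal map of $\Om$, where $K=K(\Om,q)>1$ is close enough to $1$;
\item[(c)] $K\ge1$ is arbitrary, $f$ is $K$-smoothable, and $q=q(n,K)>0$ is small enough.
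\end{itemize}
Then $f$ is quasisymmetric on $\Sigma$, and there is $C$ such that for all $p_0\in\Sigma$ and $0<r\le\diam\Sigma$,
\begin{equation}\label{eq-main}
 \int_{B(p_0,r)}\exp(q\,N_rf)\,d\sigma\le Cr^{Q-1}.
\end{equation}
\end{thm}

\begin{proof}
Quasisymmetry and \eqref{eq-main} are preserved when $f$ is composed with a bi-Lipschitz map. In cases (a) and (b) we may therefore assume, by Observation~\ref{obs-flat} and Theorem~\ref{thm-cara}, that $f$ is $\ep$-flat and $(C,C\ep)$-quasisymmetric on $\Sigma$, where $\ep$ is as small as we wish in terms of $n$ and $q$. In case (c) we take $\ep=1/2$. In all cases we can arrange that the exponent in \eqref{eq-holder} satisfies $q\ga\le1$. Let $\vartheta$ be given by Lemma~\ref{lem-chart} for this $\ep$.

\emph{Step 1: away from the characteristic points.} Let $r\le\min\{\vartheta\tau(p),\diam\Sigma\}$ and let $\varphi$ be as in Lemma~\ref{lem-chart}. For $y\in\{0\}\times(-\frac12,\frac12)^{n-1}$ put
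\[
 g_y(w)=f\bigl(\varphi((iy,0)\,w)\bigr).
\]
When $n=1$ the only parameter is $y=0$. In cases (a) and (b), the map $g_y$ is $3\ep$-flat on $P\cap B(0,10n)$, by Lemma~\ref{lem-chart} and the flatness of $f$. In case (c) it is $4K$-smoothable. By Theorem~\ref{thm-flat} or Theorem~\ref{thm-smooth}, respectively,
\[
 \int_{I_0}\exp(q\,Mg_y)\le9.
\]
If $w\in I$ and $p'=\varphi((iy,0)w)$, then \eqref{eq-comp} gives $\log a_f(p',r\ell(I))=u_{g_y}(I)-\log r+O(1)$. Hence $N_rf(p')\le Mg_y(w)+C$.

The map $(y,w)\mapsto(iy,0)w\in W$ preserves Lebesgue measure, and for $w\in I_0$ its image contains $W\cap B(0,1/4)$. Since $\varphi$ multiplies distances by factors between $r/2$ and $2r$, integration over $y$ yields
\begin{equation}\label{eq-local}
 \int_{B(p,r/8)}\exp(q\,N_rf)\,d\sigma\le Cr^{Q-1}.
\end{equation}

\emph{Step 2: the general case.} Let $r_k=2^{-k}r$. Denote by $\Sigma_k$ the set of $p\in\Sigma\cap B(p_0,r)$ for which $k$ is the least nonnegative integer with $r_k\le\vartheta\tau(p)$. By \eqref{eq-thin} these sets cover $\sigma$-almost all of $B(p_0,r)$.

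Take a maximal $r_k/8$-separated subset of $\Sigma_k$, and let $m_k$ be its cardinality. The balls of radius $r_k/16$ about its points are disjoint, and for $k\ge1$ we have $\tau\le Cr_k$ on their intersections with $\Sigma$. Lemma~\ref{lem-measure} gives, for all $k\ge0$,
\[
 m_kr_k^{Q-1}\le C4^{-k}r^{Q-1}.
\]
The balls of radius $r_k/8$ cover $\Sigma_k$, and \eqref{eq-local} applies to each of them with $r_k$ in place of $r$. By \eqref{eq-holder}, $N_rf\le N_{r_k}f+C+k\ga\log2$. The integral in \eqref{eq-main} is therefore at most
\[
 C\sum_{k\ge0}2^{q\ga k}\,m_kr_k^{Q-1}\le Cr^{Q-1}\sum_{k\ge0}2^{-k}.\qedhere
\]
\end{proof}

\medskip
{\bf The Gehring problem}
\medskip

In the next two theorems $\Sigma_r=\Sigma\cap B(p_0,r)$ is any ball of $\Sigma$ with $r\le\diam\Sigma$. The constants do not depend on the ball.

\begin{thm}[Inverse absolute continuity in $\Hn$]\label{thm-gehring}
Let $f$ be $K$-smoothable for some $K\ge1$, or more generally let $f$ and $q$ be as in Theorem~\ref{thm-main}. For every $R\ge1$ there is a Borel set $G\subset\Sigma_r$ with $\sigma(\Sigma_r\setminus G)\le CR^{-q}\sigma(\Sigma_r)$ such that
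\begin{equation}\label{eq-bilip}
 \frac{a_f(p_0,r)}{CR}\le\frac{d(f(p),f(p'))}{d(p,p')}\le CR\,a_f(p_0,r)\qquad\hbox{for distinct } p,p'\in G.
\end{equation}
Moreover, every Borel set $E\subset\Sigma_r$ satisfies
\begin{equation}\label{eq-lower}
 \Hau(f(E))\ge c\left(\frac{\sigma(E)}{\sigma(\Sigma_r)}\right)^{1+(Q-1)/q}(\diam f(\Sigma_r))^{Q-1}.
\end{equation}
In particular, $\Hau(f(E))>0$ whenever $\Hau(E)>0$.
\end{thm}

\begin{proof}
Let $G=\{p\in\Sigma_r:N_rf(p)\le\log R\}$. The bound for its complement follows from \eqref{eq-main}. By \eqref{eq-comp}, the quotient in \eqref{eq-bilip} is comparable to $a_f(p,d(p,p')/2)$, and $a_f(p,r)\approx a_f(p_0,r)$. This proves \eqref{eq-bilip}. If $\sigma(E)>0$, choose $R\approx(\sigma(\Sigma_r)/\sigma(E))^{1/q}$ so that $\sigma(E\cap G)\ge\sigma(E)/2$. The lower bound in \eqref{eq-bilip}, applied on $E\cap G$, gives \eqref{eq-lower}.
\end{proof}

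\medskip
{\bf The F.~and M.~Riesz theorem}
\medskip

We use rectifiability in the sense of Cole--Pauls~\cite{cp}, in its bi-Lipschitz form, see also Orponen~\cite{or}. That is, a set is \emph{rectifiable} if $\Hau$-almost all of it is covered by countably many bi-Lipschitz images of subsets of the vertical hyperplane $W$.

\begin{thm}[The F.~and M.~Riesz theorem in $\Hn$]\label{thm-riesz}
Let $0<\kappa<1$. Suppose that either
\begin{itemize}
\item[(a)] $\Sigma$ is a compact smooth hypersurface and $f$ is a $K_0$-quasiconformal homeomorphism of $\Hn$, or
\item[(b)] $\Om$ is a bounded smooth domain, for instance a ball, $\Sigma=\bd\Om$, and $f$ is a bounded $K_0$-quasiconformal map of $\Om$, extended to $\overline\Om$ by Theorem~\ref{thm-cara}.
\end{itemize}
Here $K_0>1$ is a constant which depends only on $n,\kappa$ in case {\rm(a)}, and only on $\Om,\kappa$ in case {\rm(b)}. Then $f(\Sigma)$ is Ahlfors $(Q-1)$-regular and rectifiable, and for all Borel sets $E\subset\Sigma_r$,
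\begin{equation}\label{eq-ainfty}
 c\left(\frac{\Hau(E)}{\Hau(\Sigma_r)}\right)^{1+\kappa}\le\frac{\Hau(f(E))}{\Hau(f(\Sigma_r))}\le C\left(\frac{\Hau(E)}{\Hau(\Sigma_r)}\right)^{1-\kappa}.
\end{equation}
In particular $f(\Sigma)$ has Hausdorff dimension $Q-1$, and in case {\rm(b)} we have $\Hau(\bd f(\Om))<\infty$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm-main} with $q=(Q-1)/\kappa$, and write $a=a_f(p_0,r)$. Let $E\subset\Sigma_r$ be compact, let $s$ be small, and let $\{p_i\}$ be a maximal $s$-separated subset of $E$. By \eqref{eq-comp} and Lemma~\ref{lem-measure},
\[
 \bigl(\diam f(\Sigma\cap B(p_i,s))\bigr)^{Q-1}\le C\int_{B(p_i,s/2)}a_f(p,s)^{Q-1}\,d\sigma(p)\le Ca^{Q-1}\int_{B(p_i,s/2)}e^{(Q-1)N_rf}\,d\sigma.
\]
The balls $B(p_i,s)$ cover $E$, and the balls $B(p_i,s/2)$ are disjoint. Summing and letting $s\to0$, we obtain
\[
 \Hau(f(E))\le Ca^{Q-1}\int_Ee^{(Q-1)N_rf}\,d\sigma.
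\]
This inequality passes to relatively open sets by exhaustion, and then to Borel sets by outer regularity. H\"older's inequality and \eqref{eq-main} give
\[
 \Hau(f(E))\le C\left(\frac{\sigma(E)}{\sigma(\Sigma_r)}\right)^{1-\kappa}(\diam f(\Sigma_r))^{Q-1}.
\]
Taking $E=\Sigma_r$ here and in \eqref{eq-lower}, we find that $\Hau(f(\Sigma_r))\approx(\diam f(\Sigma_r))^{Q-1}$. Now \eqref{eq-ainfty} follows from the same two inequalities.

By quasisymmetry, every ball of $f(\Sigma)$ of radius $R\le\diam f(\Sigma)$ lies between the images of two balls of $\Sigma$, and both images have diameter comparable to $R$. Hence $f(\Sigma)$ is Ahlfors $(Q-1)$-regular.

The sets $G$ of Theorem~\ref{thm-gehring} and the charts of Lemma~\ref{lem-chart} cover $\sigma$-almost all of $\Sigma$ by countably many bi-Lipschitz images of subsets of $W$, on each of which $f$ is bi-Lipschitz. The remaining null set has a null image by \eqref{eq-ainfty}. Finally, in case (b) we have $\bd f(\Om)=f(\Sigma)$, because $f$ is open on $\Om$ and a homeomorphism of $\overline\Om$.
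\end{proof}

The following example adapts the Cantor set constructions of Gehring--V\"ais\"al\"a~\cite{gv} and Balogh~\cite{ba1}. It shows that Theorem~\ref{thm-riesz} fails for large dilatation, even for smoothable mappings.

\begin{ex}\label{ex-large}
For every $\alpha<Q$ and every $\Sigma$ there is a smoothable map for which the image of $\Sigma$ has dimension greater than $\alpha$. To see this, let $B=B(0,1)$. Choose $N$ disjoint closed balls $S_i'(\overline B)\subset B$ of a radius $r'$ with $N(r')^\alpha>1$. Choose also $N$ disjoint closed balls $S_i(\overline B)\subset B$ centered on $W$. Here $S_i$, $S_i'$ are compositions of a dilation and a left translation.

There is a contact diffeomorphism $h$, compactly supported in $B$, which equals $S_i'S_i^{-1}$ near $S_i(\overline B)$. It is obtained by shrinking the balls, translating them along disjoint paths and expanding them again, with the contact Hamiltonians cut off near the moving balls. Let $f_0$ be the identity, and let $f_{k+1}=S_i'f_kS_i^{-1}$ on $S_i(B)$ and $f_{k+1}=h$ elsewhere. These are contact diffeomorphisms whose dilatation is at most that of $h$, and they converge uniformly to a homeomorphism $f$. The map $f$ takes the limit set of the $S_i$, which lies in $W\cap B$, onto the limit set of the $S_i'$, which has dimension $\log N/\log(1/r')>\alpha$. The required map is $f\circ\varphi^{-1}$, with $\varphi$ from Lemma~\ref{lem-chart}.
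\end{ex}

\begin{rem}
Our arguments do not determine the best value of $K_0$. For large dilatation, Theorem~\ref{thm-gehring} is proved only for smoothable maps of the whole group. We make no claim about general quasiconformal maps of large dilatation, or about maps of large dilatation defined on one side of $\Sigma$.
\end{rem}

\appendix
\section{Appendix}

Here we prove the two lemmas on smooth hypersurfaces stated in Section~\ref{sec-prelim}. The constants depend on $\Sigma$ and $\rho$.

\subsection{Straightening a hypersurface}

\begin{proof}[Proof of Lemma~\ref{lem-chart}]
We use Moser's method. After a left translation and a unitary rotation we may assume that $p=0$ and $\nabla_0\rho(0)=\tau(p)Y_1$. Put $\rho_1=\rho\circ\delta_r/(r\tau(p))$ and $\rho_s=(1-s)y_1+s\rho_1$. By Taylor's formula and $r\le\vartheta\tau(p)$, we have $\rho_1-y_1=O(\vartheta)$ in $C^k$ on any fixed bounded set, for any fixed $k$.

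The contact vector field with Hamiltonian $H$ is $V_H=H\bd_t+\frac14\sum_j(X_jH\,Y_j-Y_jH\,X_j)$. We look for functions $H_s$ with $V_{H_s}\rho_s+\bd_s\rho_s=0$, that is,
\[
 \tfrac14\sum_j\bigl(Y_j\rho_s\,X_jH_s-X_j\rho_s\,Y_jH_s\bigr)+H_s\,\bd_t\rho_s=y_1-\rho_1.
\]
This is a linear transport equation along a vector field which is $O(\vartheta)$-close to $X_1/4$. The integral curves of $X_1$ are straight lines crossing $\{x_1=0\}$. For small $\vartheta$, the method of characteristics therefore gives a solution on $B(0,40n)$ which vanishes on $\{x_1=0\}$, is smooth in all the variables and is $O(\vartheta)$ in $C^2$. Since $\rho_1(0)=0$, the equation also gives $dH_s(0)=0$.

Multiply $H_s$ by a fixed cutoff function which is supported in $B(0,40n)$ and equals $1$ on $B(0,30n)$. The time-one map $\psi$ of $V_{H_s}$ is a compactly supported contact diffeomorphism. It fixes $0$, is $O(\vartheta)$-close to the identity in $C^1$, and satisfies $\rho_1\circ\psi=y_1$ on $B(0,20n)$. So $\varphi=\delta_r\circ\psi$ satisfies (b).

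To prove (a), join $w$ to $w'$ by a horizontal curve $\zeta$ of length $l\le Cd(w,w')$. The horizontal curves $w^{-1}\zeta$ and $\psi(w)^{-1}\psi(\zeta)$ start at $0$, and the $z$-components of their velocities differ by a relative error $O(\vartheta)$. Their endpoints thus differ by $O(\vartheta l)$ in $z$ and by $O(\vartheta l^2)$ in $t$. Hence
\[
 d(\psi(w'),\psi(w)w^{-1}w')\le C\sqrt\vartheta\,d(w,w'),
\]
and (a) holds with $T_ww'=\delta_r(\psi(w)w^{-1}w')$ when $\vartheta$ is small.
\end{proof}

\subsection{The measure near the characteristic set}

\begin{proof}[Proof of Lemma~\ref{lem-measure}]
The measure $\sigma$ is comparable to $\tau$ times the Euclidean area measure, by Franchi--Serapioni--Serra Cassano~\cite[Corollary 7.7]{fssc}; the characteristic set is $\sigma$-null by Balogh~\cite{ba2}.

Near a characteristic point, $\Sigma$ is a graph $t=h(z)$ over a Euclidean ball, and $\tau\approx|V|$ for the vector field $V=(\bd_xh-2y,\ \bd_yh+2x)$. Since $\bd_{x_1}V_{n+1}-\bd_{y_1}V_1=4$, we may shrink the ball so that one of these two derivatives has absolute value at least $1$ throughout. By Fubini's theorem,
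\begin{equation}\label{eq-fub}
 |\{z:\ |z-z_0|<r,\ |V(z)|\le s\}|\le Csr^{2n-1}.
\end{equation}
Finitely many such graphs cover $\{\tau\le s_0\}$ for some $s_0>0$. As $Q-3=2n-1$, this proves \eqref{eq-thin} for $s\le s_0$.

By compactness it suffices to show $\sigma(B(p,r))\approx r^{Q-1}$ for small $r$. Take $\vartheta$ from Lemma~\ref{lem-chart} with $\ep=1/2$. If $r\le\vartheta\tau(p)$, the estimate follows from that lemma. Otherwise $p=(z_0,h(z_0))$ lies in one of the graphs and $\tau\le Cr$ on $\Sigma\cap B(p,r)$, so \eqref{eq-thin} gives the upper bound. For the lower bound, the last coordinate of $p^{-1}(z,h(z))$ is $V(z_0)\cdot(z-z_0)+O(|z-z_0|^2)$. Hence $B(p,r)$ contains the graph over a ball $\{|z-z_0|<cr\}$. By \eqref{eq-fub} we have $|V|\ge c'r$ on half of this ball, and so $\sigma(B(p,r))\ge c''r^{2n+1}$.

Finally, for $s>s_0$ the estimate \eqref{eq-thin} follows from $\sigma(B(p,r))\le Cr^{Q-1}$.
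\end{proof}

\end{document}
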